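\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dimH}{\operatorname{dim}_{\mathcal H}}
\newcommand{\rk}{\operatorname{rk}}

\title{A universal multifractal law for the trajectories of vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the linear limit of the binormal flow, the trajectories of a periodic vortex filament are Fourier series
$f(t)=\sum_n c_n e^{2\pi i n^2t}$. We study their multifractality for arbitrary coefficients. If $f$ is in $H^\gamma$ for some $\gamma>1/4$ and is not smooth, we prove that every number between its global H\"older exponent and its Sobolev exponent is a local H\"older exponent, and that on this interval the spectrum of singularities grows with slope at least $4$. We also prove a converse, which classifies the spectra on this interval. As a consequence, the law $4\alpha-2$, known for regular polygons, holds at every corner of every filament of finite total curvature. For the nonlinear binormal flow, it holds for the velocity of closed filaments whose curvature has a kink. The proofs rest on a new unique continuation theorem: a series with square frequencies is determined, through finite linear relations, by its values on any set of positive measure.
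\end{abstract}

\maketitle

\section{Introduction}

Write $e(t)=e^{2\pi i t}$. The limit trajectories of regular polygonal vortex filaments are described by
\begin{equation}\label{eq:R}
R_{x_0}(t)=\sum_{n\neq0}\frac{e(n^2t+nx_0)}{n^2}.
\end{equation}
Banica, Eceizabarrena, Nahmod and Vega \cite{BENV} proved that for rational $x_0$ this function is intermittent, and that the times where its H\"older exponent is $\alpha\in[1/2,3/4]$ form a set of dimension $4\alpha-2$. Their proofs, like that of Jaffard \cite{Ja96} for $x_0=0$, start from an exact evaluation of Gauss sums, and so depend on the special form of the datum. Real filaments are not regular polygons, and one would like to know whether multifractality belongs to this datum or to the equation.

In this article we answer this question by studying the general trajectory
\begin{equation}\label{eq:f}
f(t)=\sum_{n\geq0}c_n\,e(n^2t),
\end{equation}
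with no structure assumed on the coefficients.
\begin{itemize}
\item We prove that a single time where $f$ is rougher than it is in quadratic mean forces a continuum of H\"older exponents, and we determine all the spectra that can result (Theorem~\ref{thm:Law}).
\item We deduce that the law $4\alpha-2$ and the intermittency of the regular polygon hold at any corner of any filament of finite total curvature (Theorem~\ref{thm:Corner}).
\item We transfer the first result to the nonlinear binormal flow, for filaments with $H^s$ curvature, $s>1$, without smallness or symmetry assumptions (Theorem~\ref{thm:Nonlinear}).
\end{itemize}
The main new tool is a unique continuation theorem from measurable sets (Theorem~\ref{thm:UC}), which we prove by reduction modulo a prime. We combine it with a recent inequality of Lewko \cite{Le}. Together they replace the asymptotic expansions and the Diophantine approximation of earlier works.

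\subsection{Multifractality and intermittency}
A signal is multifractal if its local regularity takes many values, on sets of different dimensions. It is intermittent if the moments of its small scales do not all scale in the same way. Frisch and Parisi proposed that in turbulence these two phenomena are related by a Legendre transform \cite{Fr}. For general functions this gives only an upper bound for the dimensions \cite{Ja97}. For instance, a function with one cusp is intermittent, but has a single singular point. We will see that this cannot happen for \eqref{eq:f}, because the dynamics reproduces every singularity.

\subsection{Series with square frequencies as trajectories of filaments}\label{sec:VFE}
The binormal flow is the equation $\boldsymbol X_t=\boldsymbol X_x\times\boldsymbol X_{xx}$ for a curve in $\R^3$ parametrized by arclength. Its relation to \eqref{eq:R} was discovered by De la Hoz and Vega \cite{DV} and proved, for a family of polygonal lines, by Banica and Vega \cite{BV}. When the filament is nearly straight at the scale of its period, as is a polygon with many sides, the linearized equation for the normal displacement is the periodic Schr\"odinger equation. Its solutions at a fixed $x_0$ are, after rescaling, the series \eqref{eq:f}. If the initial curvature is a finite complex measure $\kappa$ on $\T=\R/\Z$, the trajectory is, up to an affine function of $t$ and a constant factor,
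\begin{equation}\label{eq:Rkappa}
R_{\kappa,x_0}(t)=\sum_{n\neq0}\widehat\kappa(n)\,\frac{e(n^2t+nx_0)}{n^2}=\int_\T R_{x_0-y}(t)\,d\kappa(y).
\end{equation}
The corners are the atoms of $\kappa$, and the regular polygon is $\kappa=\delta_0$.

For the nonlinear flow we use Hasimoto's transformation \cite{Ha}; see \cite{NSVZ,RRS} for data of finite regularity. Let $\boldsymbol T=\boldsymbol X_x$, let $(\boldsymbol T,\boldsymbol e_1,\boldsymbol e_2)$ be a parallel frame and $\boldsymbol N=\boldsymbol e_1+i\boldsymbol e_2$. The filament function $\psi=\boldsymbol T_x\cdot\boldsymbol N$ solves
\begin{equation}\label{eq:NLS}
i\psi_t+\psi_{xx}+\tfrac12|\psi|^2\psi=0,
\end{equation}
and the filament is recovered from
\begin{equation}\label{eq:Frame}
\boldsymbol T_x=\operatorname{Re}(\bar\psi\boldsymbol N),\qquad
\boldsymbol N_x=-\psi\boldsymbol T,\qquad
\boldsymbol N_t=-i\psi_x\boldsymbol T+\tfrac i2|\psi|^2\boldsymbol N,\qquad
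\boldsymbol X_t=\operatorname{Im}(\bar\psi\boldsymbol N).
\end{equation}
For a closed curve of length $2\pi$ we have $\psi(x,0)=e^{ikx}u_0(x)$, where $u_0$ is $2\pi$-periodic and $e^{2\pi ik}$ is the holonomy of the frame. For a plane curve we may take $k=0$, and $u_0$ is the curvature. In general
\begin{equation}\label{eq:Galilean}
\psi(x+2kt,t)=e^{i(kx+k^2t)}\,u(x,t),
\end{equation}
where $u$ is the periodic solution of \eqref{eq:NLS} with datum $u_0$. If $u_0\in H^s$ with $s\geq0$, then $u\in C(\R;H^s)$ by \cite{Bo}.

\subsection{Definitions and notation}

\subsubsection{H\"older regularity and spectrum of singularities}
We write $f\in\mathcal C^\alpha(t)$ if $|f(t+h)-\Pi(h)|\leq C|h|^\alpha$ for small $h$ and some polynomial $\Pi$ of degree at most $\alpha$. We set
\[
\alpha_f(t)=\sup\{\alpha: f\in\mathcal C^\alpha(t)\},\qquad d_f(\alpha)=\dimH\{t:\alpha_f(t)=\alpha\},
\]
with $\dimH\emptyset=-\infty$.

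\subsubsection{Global exponents}
The global H\"older exponent and the Sobolev exponent of $f$ are
\[
\beta_f=\sup\{\beta:f\in C^\beta(\T)\},\qquad \gamma_f=\sup\{\gamma:f\in H^\gamma(\T)\},
\]
where $\|g\|_{H^\sigma}^2=\sum_k(1+|k|)^{2\sigma}|\widehat g(k)|^2$. To include real and imaginary parts of trajectories, we allow frequencies in
\[
\Lambda=\{\pm n^2:n\in\Z\}.
\]
Let $\mathcal S$ be the class of functions with frequencies in $\Lambda$ and $1/4<\gamma_f<\infty$. It contains every non-smooth trajectory whose initial displacement is in $H^{1/2+\epsilon}$. By the Cauchy--Schwarz inequality, each $f\in\mathcal S$ is continuous and satisfies $\gamma_f-1/4\leq\beta_f\leq\gamma_f$.

\subsubsection{Intermittency exponents}
Following \cite{BENV}, fix a smooth $\Phi$ that vanishes near $0$ and equals $1$ outside $(-2,2)$. Let $P_{\geq N}$ be the Fourier multiplier $\Phi(k/N)$, and
\[
\eta_f(p)=\liminf_{N\to\infty}\frac{\log\|P_{\geq N}f\|_p^p}{\log(1/N)}.
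\]
We call $f$ intermittent if $\eta_f(p)<p\,\eta_f(2)/2$ for some $p>2$.

\subsection{Results}
Our main result is the following.

\begin{thm}\label{thm:Law}
Let $f\in\mathcal S$, and write $\beta=\beta_f$, $\gamma=\gamma_f$ and $d=d_f$. Then
\begin{equation}\label{eq:Admissible}
\begin{gathered}
d \text{ is a right-continuous map from } [\beta,\gamma] \text{ to } [0,1],\qquad d(\gamma)=1,\\
d(\alpha')-d(\alpha)\geq4(\alpha'-\alpha)\qquad\text{for }\ \beta\leq\alpha\leq\alpha'\leq\gamma.
\end{gathered}
\end{equation}
These dimensions do not change if $t$ is restricted to an open interval.

Conversely, let $\gamma>1/4$ and $\beta\leq\gamma$, and let $d$ satisfy \eqref{eq:Admissible}. Then there is a series \eqref{eq:f} with $\beta_f=\beta$, $\gamma_f=\gamma$ and $d_f=d$ on $[\beta,\gamma]$.
\end{thm}

\begin{rem}\label{rem:Law}\hfill
\begin{enumerate}
\item[(a)] There are no exponents below $\beta_f$, and \eqref{eq:Admissible} gives
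\begin{equation}\label{eq:Sandwich}
4(\alpha-\beta_f)\leq d_f(\alpha)\leq1-4(\gamma_f-\alpha),\qquad \beta_f\leq\alpha\leq\gamma_f.
\end{equation}
The two sides agree when $\gamma_f-\beta_f=1/4$. Thus, if $c_n=O(n^{-2})$ and $\beta_f\leq 1/2$, for instance if $\alpha_f(t)=1/2$ at one time, then $d_f(\alpha)=4\alpha-2$ on $[1/2,3/4]$. An example is $\sum_\ell \ell^{-2}\sin(2\pi\ell^2t)$, summed over the primes.

\item[(b)] We have $\eta_f(2)=2\gamma_f$, and Bernstein's inequality gives $\beta_f\leq\eta_f(p)/p\leq\beta_f+1/p$. So $f$ is intermittent if and only if $\beta_f<\gamma_f$. By the theorem, \emph{every intermittent trajectory in $\mathcal S$ is multifractal}.

\item[(c)] The spectrum need not be concave, so the Frisch--Parisi formula can fail. Theorem~\ref{thm:Formula} gives a formula for $d_f$, in terms of global norms, that holds for all $f\in\mathcal S$.

\item[(d)] The first half of the theorem holds for frequencies $\pm n^j$ with any $j\geq2$, hence for the Airy equation. In the proof, use the primes $\ell\equiv1\pmod{2j}$, and a character of order $j$ in place of the Legendre symbol.

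\item[(e)] We do not describe the exponents larger than $\gamma_f$, such as the exponent $3/2$ of $R_0$.
\end{enumerate}
\end{rem}

For filaments with a corner, the answer does not depend on the shape.

\begin{thm}\label{thm:Corner}
Let $\kappa$ be a finite complex measure with $\kappa(\{x_0\})\neq0$, and let $f=R_{\kappa,x_0}$. Then
\[
d_f(\alpha)=4\alpha-2\qquad\text{for }\ 1/2\leq\alpha\leq3/4,
\]
and $\alpha_f(t)=3/4$ for almost every $t$. Moreover, for $1<p<\infty$ and large $N$,
\begin{equation}\label{eq:Filters}
\|P_{\geq N}f\|_p^p\simeq
\begin{cases}
N^{-p/2-1},&p>4,\\
N^{-3}\log N,&p=4,\\
N^{-3p/4},&p<4.
\end{cases}
\end{equation}
\end{thm}

\begin{rem}
The theorem covers polygons with arbitrary angles and incommensurable sides, curved sides, and infinitely many corners. In all these cases the flatness $\|P_{\geq N}f\|_4^4/\|P_{\geq N}f\|_2^4$ grows like $\log N$, and the Frisch--Parisi formula $d_f(\alpha)=\inf_{p>1}(1+\alpha p-\eta_f(p))$ holds on $[1/2,3/4]$.
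\end{rem}

We now turn to the binormal flow itself, with the notation of Section~\ref{sec:VFE}.

\begin{thm}\label{thm:Nonlinear}
Let $1<s<3/2$, $u_0\in H^s(\R/2\pi\Z)$ and $k,x_0\in\R$. Let $\boldsymbol X$ be the solution of the binormal flow with initial filament function $e^{ikx}u_0(x)$. Define
\[
\boldsymbol v(t)=\boldsymbol X_t(x_0+2kt,t),\qquad f(t)=\sum_{n\in\Z}\widehat{u_0}(n)\,e^{inx_0}\,e(-n^2t),\qquad\theta=\frac s2+\frac14.
\]
Then $\min(\alpha_{\boldsymbol v}(2\pi t),\theta)=\min(\alpha_f(t),\theta)$ for all $t$, and hence $d_{\boldsymbol v}(\alpha)=d_f(\alpha)$ for $\alpha<\theta$.

In particular, suppose that the initial filament is a closed $C^2$ curve whose third derivative has bounded variation and a jump at $x_0$. Then, on every time interval,
\[
d_{\boldsymbol v}(\alpha)=4\alpha-2\qquad\text{for }\ 1/2\leq\alpha\leq3/4.
\]
\end{thm}

\begin{rem}\hfill
\begin{enumerate}
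\item[(a)] For a plane initial curve, $\boldsymbol v$ is the velocity of the material point $x_0$. The last statement applies to any plane polygon whose corners have been rounded with continuous, piecewise linear curvature. The nonlinear evolution of sharp corners is critical for the scaling, and is not covered.
\item[(b)] Taking $u_0=\sum c_ne^{inx}$ with the coefficients given by Theorem~\ref{thm:Law}, we see that every $d$ as in \eqref{eq:Admissible} with $1/2<\gamma<1$ occurs for the nonlinear flow, for a filament that need not be closed.
\end{enumerate}
\end{rem}

Last, we state the unique continuation theorem behind these results.

\begin{thm}\label{thm:UC}
Let $Z\subset\T$ have positive measure. For almost every $t\in\T$ there are finitely many $y_j\in\mathbb Q$ with $t+y_j\in Z$, and $\lambda_j\in\mathbb C$, such that every continuous $f$ with frequencies in $\Lambda$ satisfies
\[
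f(t+h)=\sum_j\lambda_j\,f(t+y_j+h)\qquad\text{for all }h\in\R.
\]
\end{thm}

\begin{rem}\label{rem:ZeroOne}
Several zero--one laws follow at once. Taking $Z=\{\alpha_f>\alpha\}$ shows that $\alpha_f$ is constant almost everywhere. In the same way, $f$ is differentiable either almost everywhere or almost nowhere. Applying the theorem to partial sums, a trigonometric series with frequencies in $\Lambda$ converges either almost everywhere or almost nowhere. For $f\in\mathcal S$ the almost everywhere value of $\alpha_f$ is at least $\gamma_f$. We do not know whether it always equals $\gamma_f$.
\end{rem}

\subsection{Related literature}
Jaffard \cite{Ja96} computed the spectrum of $R_0$. The case $\kappa=\delta_{x_0}$ of Theorem~\ref{thm:Corner} is contained in \cite{Ja96,BENV}, and \cite{BENV} also gives bounds for the spectrum of $R_{x_0}$ when $x_0$ is irrational. Chamizo and Ubis \cite{CU} bounded the spectra of series with polynomial frequencies and coefficients $n^{-a}$, using complete exponential sums. For general coefficients of regular size, Chamizo and C\'ordoba \cite{CC} studied the box dimension of the graph. The problem of prescribing a spectrum, with no restriction on the frequencies, is treated in \cite{Ja00,BS}.

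Lewko \cite{Le} recently confirmed Bourgain's conjecture on the $\Lambda(4)$ constant of the squares. Lemma~\ref{lem:Relations}(a) is the key inequality of his paper, and the idea of using it to compare norms of polynomials with square frequencies is his. We use it for capacitary norms. To reach Hausdorff dimensions one must also localize to very irregular sets, and this is the role of Theorem~\ref{thm:UC}.

Uniqueness theorems and zero--one laws on sets of positive measure are classical for lacunary series \cite[Chapter V]{Zy}, \cite{Na}. Their proofs use inequalities of $\Lambda(p)$ type, which for the squares are an open problem of Rudin \cite{Ru}. For frequencies $n^2$ alone, the theorem of F.~and M.~Riesz shows that a nonzero $f$ cannot vanish on $Z$, but it does not propagate regularity. Our proof is algebraic. It borrows a determinant argument from coding theory \cite{GK} and the use of a canonical maximal subspace from \cite{HN}.

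\subsection{Structure of the article}
Section~\ref{sec:Overview} explains the strategy and collects the tools from arithmetic and potential theory. In Section~\ref{sec:Prelim} we introduce the quantities that measure local regularity. Theorem~\ref{thm:UC} is proved in Section~\ref{sec:UC}, Theorem~\ref{thm:Law} in Section~\ref{sec:Law}, Theorem~\ref{thm:Corner} in Section~\ref{sec:Corner} and Theorem~\ref{thm:Nonlinear} in Section~\ref{sec:Nonlinear}. Appendix~\ref{sec:Smoothing} contains a smoothing estimate for \eqref{eq:NLS}.

\section{An overview of the argument and of the tools}\label{sec:Overview}

\subsection{General argument}
The squares occupy about half of the classes modulo a prime $\ell$. As a result, if $f$ oscillates by $\lambda$ at scale $r$ near $t$, then it oscillates on average by at least about $\lambda/\sqrt\ell$ near the points $t+b/\ell$. The primes of size $Q$ provide about $Q^2$ such points. With $Q=r^{-2\delta}$, we lose $r^\delta$ in amplitude and gain $r^{-4\delta}$ in number. This is the origin of the slope $4$.

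Counting points at each scale does not give a Hausdorff dimension, since the sets found at different scales might avoid one another. We must rule out that the oscillations are small, at all scales, on a fixed set of positive measure. This set may be nowhere dense, which is why we need Theorem~\ref{thm:UC}.

\subsection{Averages over primes: Lewko's inequality and Chebotarev's theorem}
From now on, $\ell$ denotes a prime with $\ell\equiv1\pmod4$, and $\Sigma_q$ is the set of squares in $\Z/q\Z$. Thus $\Lambda$ reduces modulo $\ell$ into $\Sigma_\ell$, which has $(\ell+1)/2$ elements.

\begin{lem}\label{lem:Relations}
There are identities $f(t)=\sum_{b\bmod\ell}\lambda_b\,f(t+b/\ell)$, valid for all $t$ and all continuous $f$ with frequencies in $\Lambda$, of each of the following kinds.
\begin{enumerate}
\item[(a)] \textup{(Lewko \cite{Le})} $|\lambda_b|\leq2/\sqrt\ell$ for all $b$.
\item[(b)] $\lambda$ is supported in any prescribed set $B$ of $(\ell+1)/2$ classes, and $\sum_b|\lambda_b|\leq\ell^{\ell^2}$.
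\end{enumerate}
\end{lem}

\begin{proof}
We need $\sum_b\lambda_be(bk/\ell)=1$ for $k\in\Sigma_\ell$.

(a) The Legendre symbol satisfies $\chi(k)=\ell^{-1/2}\sum_b\chi(b)e(bk/\ell)$. Take $\lambda_b=\ell^{-1/2}\chi(b)+\ell^{-1}$.

(b) Chebotarev's theorem says that all minors of $(e(bk/\ell))_{b,k}$ are nonzero; see \cite{Ta}. Let $n=(\ell+1)/2$. The minor indexed by $B\times\Sigma_\ell$ is a nonzero algebraic integer whose $\ell-1$ conjugates have modulus at most $n!\leq\ell^n$. So its modulus is at least $\ell^{-n(\ell-2)}$. Cramer's rule gives $|\lambda_b|\leq\ell^{n(\ell-1)}$.
\end{proof}

Let $M_\ell g(t)=\ell^{-1}\sum_{b\bmod\ell}g(t+b/\ell)$. For $Q\geq Q_0$, a large absolute constant, let $T_Q$ be the average of $M_\ell$ over $\ell\in(Q,2Q]$. This operator is positive and preserves the mean. There are $\simeq Q/\log Q$ primes in the average, and at most $\log|k|/\log Q$ of them divide $k\neq0$. Hence
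\begin{equation}\label{eq:Multiplier}
|\widehat{T_Qg}(k)|\lesssim\frac{\log(2|k|)}{Q}\,|\widehat g(k)|,\qquad k\neq0.
\end{equation}

\subsection{Hausdorff dimension and Sobolev spaces}
We use two standard facts. First, for $0\leq\sigma<1$ we have $\||g|\|_{H^\sigma}\lesssim\|g\|_{H^\sigma}$. So the real functions in $H^\sigma$ are closed under maxima and minima. Second, let $0<s<1$. A Borel set of dimension greater than $s$ carries a probability measure in $H^{-(1-s)/2}$, and a set that carries such a measure has dimension at least $s$; see \cite[Chapters 2 and 3]{Ma}.

Our lower bounds come from the next lemma. It is a variant of the constructions of Kaufman \cite{Ka} and of Persson and Reeve \cite{PR}.

\begin{lem}\label{lem:Baire}
Let $\sigma_n\in(0,1)$ decrease to $\sigma\geq0$. Let $U_n\subset\T$ be open sets such that no nonzero $w\in H^{\sigma_n}$ vanishes almost everywhere on $U_n$. Then, for every open interval $J$, the set $J\cap\bigcap_nU_n$ carries a probability measure that belongs to $H^{-\sigma'}$ for all $\sigma'>\sigma$.
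\end{lem}

\begin{proof}
The constant $1$ is a limit in $H^{-\sigma_n}$ of nonnegative functions in $C_c^\infty(U_n)$. Otherwise the Hahn--Banach theorem would give a real $g\in H^{\sigma_n}$ with $\int g>0$ and $g\leq0$ almost everywhere on $U_n$, and $w=\max(g,0)$ would contradict the hypothesis.

Take $0\leq\phi_0\in C_c^\infty(J)$ with integral $1$. Multiplication by a smooth function is continuous on $H^{-\sigma_n}$. So we can choose inductively $0\leq\chi_n\in C_c^\infty(U_n)$ such that $\phi_n=\phi_{n-1}\chi_n$ satisfies $\|\phi_n-\phi_{n-1}\|_{H^{-\sigma_n}}\leq4^{-n}$. The sequence $\phi_n$ converges in $H^{-\sigma'}$ for every $\sigma'>\sigma$. Its limit is a nonnegative measure of mass at least $2/3$, supported in $\bigcap_n\operatorname{supp}\phi_n\subset J\cap\bigcap_nU_n$.
\end{proof}

\section{Preliminary results on the local regularity}\label{sec:Prelim}

In this section $f$ is continuous with frequencies in $\Lambda$, and $m\geq1$ is an integer. The scale $r\leq1/4$ is always a power of $2$, and $L=\log(1/r)$. Constants do not depend on $r$ or $Q$.

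\subsection{The local oscillation}
Define
\[
\Omega_r(t)=\Omega_rf(t)=\inf_{\deg\Pi\leq m}\ \sup_{h\in\R}\frac{|f(t+h)-\Pi(h)|}{(1+|h|/r)^{m+1}}.
\]
This is a seminorm of $f(t+\cdot)$. Therefore
\begin{equation}\label{eq:Transfer}
f=\sum_j\lambda_jf(\cdot+y_j)\quad\Longrightarrow\quad\Omega_r(t)\leq\sum_j|\lambda_j|\,\Omega_r(t+y_j).
\end{equation}
Translating the polynomial shows that
\begin{equation}\label{eq:Slow}
\Omega_r(t')\leq(1+|t-t'|/r)^{m+1}\,\Omega_r(t),
\end{equation}
so $\Omega_r$ is continuous. If $\varphi$ is a Schwartz function such that $\widehat\varphi$ vanishes near $0$, and $\varphi_r=r^{-1}\varphi(\cdot/r)$, then
\begin{equation}\label{eq:LP}
|f*\varphi_r|\lesssim\Omega_r,
\end{equation}
because $\varphi$ annihilates polynomials.

\begin{lem}\label{lem:Osc}
Let $0<\alpha<m$.
\begin{enumerate}
\item[(a)] If $\alpha_f(t)>\alpha$, then $\Omega_r(t)=O(r^\alpha)$. If $\Omega_r(t)=O(r^\alpha)$, then $\alpha_f(t)\geq\alpha$.
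\item[(b)] If $f\in C^\alpha(\T)$, then $\|\Omega_r\|_\infty\lesssim r^\alpha$.
\item[(c)] If $f\in H^\alpha$ and $\alpha>1/4$, then $\|\Omega_r\|_2\lesssim r^{\alpha-\epsilon}$ for every $\epsilon>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $f$ is bounded, the inequality that defines $\mathcal C^\alpha(t)$ extends to all $h\in\R$. This gives (b) and the first part of (a).

For the second part we may assume that $\alpha\notin\Z$. Let $\Pi_r$ be nearly optimal in the definition of $\Omega_r(t)$. Then $\Pi_r-\Pi_{r/2}=O(r^\alpha)$ on $[-r,r]$, so its coefficient of degree $j$ is $O(r^{\alpha-j})$. For $j<\alpha$, the coefficient of degree $j$ of $\Pi_r$ thus converges with error $O(r^{\alpha-j})$. For $j>\alpha$, it is $O(r^{\alpha-j})$. The limits define a polynomial $\Pi$ with $|f(t+h)-\Pi(h)|\lesssim r^\alpha$ for $|h|\leq r$.

For (c), let $F$ be a trigonometric polynomial of degree at most $N$, and put
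\[
F_r^*(t)=\sup_h\frac{|F(t+h)|}{1+|h|/r}.
\]
Reproducing $F$ with a Schwartz kernel gives $|F(t)|^4\lesssim N\int_\R|F(t+y)|^4(1+N|y|)^{-4}dy$. If $rN\geq1$, this implies $F_r^*(t)^4\lesssim N\int_\R|F(t+y)|^4(1+|y|/r)^{-4}dy$. As $F_r^*$ increases with $r$, we get $\|F_r^*\|_4\lesssim(1+rN)^{1/4}\|F\|_4$ for all $r$. Now $\Omega_rF\leq F_r^*$, and $\Omega_rF\leq r^m(F^{(m)})_r^*$ by Taylor's formula. Hence
\[
\|\Omega_rF\|_4\lesssim\min\big((rN)^m,(rN)^{1/4}\big)\,\|F\|_4.
\]
Apply this to the dyadic blocks $F$ of $f$. By the divisor bound, $\|F\|_4\lesssim N^\epsilon\|F\|_2\lesssim N^{\epsilon-\alpha}$. If $\alpha-\epsilon>1/4$, the sum over dyadic $N$ is $O(r^{\alpha-\epsilon})$.
\end{proof}

\subsection{Capacitary norms}
For $0\leq\sigma\leq1/2$, let
\[
[\Omega_r]_\sigma=\inf\{\|g\|_{H^\sigma}:g\geq\Omega_r\text{ almost everywhere}\}.
\]
Thus $\|\Omega_r\|_2=[\Omega_r]_0\leq[\Omega_r]_\sigma\leq\|\Omega_r\|_\infty$. Take an admissible $g$ with $\|g\|_{H^\sigma}\leq2[\Omega_r]_\sigma$, and convolve it with a smooth probability density at scale $r$, supported in $[-r,r]$. By \eqref{eq:Slow}, a constant multiple $g_r$ of the result satisfies
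\begin{equation}\label{eq:Majorant}
g_r\geq\Omega_r\ \text{ everywhere},\qquad\sum_k(1+|k|)^{2\sigma}(1+r|k|)^4\,|\widehat{g_r}(k)|^2\lesssim[\Omega_r]_\sigma^2.
\end{equation}
In particular, for every probability measure $\mu$,
\begin{equation}\label{eq:Pairing}
\int\Omega_r\,d\mu\lesssim[\Omega_r]_\sigma\Big(\sum_k\frac{|\widehat\mu(k)|^2}{(1+|k|)^{2\sigma}(1+r|k|)^4}\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:Split}
Let $0\leq\sigma\leq\sigma+\delta\leq1/2$ and $Q\geq Q_0$. There is $v\geq0$ such that
\[
\Omega_r\leq C\sqrt Q\,[\Omega_r]_\sigma+v,\qquad\|v\|_{H^{\sigma+\delta}}\lesssim\frac{L\,r^{-\delta}}{\sqrt Q}\,[\Omega_r]_\sigma.
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:Relations}(a) and \eqref{eq:Transfer} give $\Omega_r\leq2\sqrt\ell\,M_\ell\Omega_r$. Averaging in $\ell$, we get $\Omega_r\leq3\sqrt Q\,T_Qg_r$. Take $v=3\sqrt Q\,|T_Qg_r-\int g_r|$. The bounds follow from \eqref{eq:Multiplier} and \eqref{eq:Majorant}, because $|k|^\delta\log(2|k|)(1+r|k|)^{-2}\lesssim Lr^{-\delta}$.
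\end{proof}

The choice $Q=Q_0r^{-\delta}$ gives
\begin{equation}\label{eq:Lipschitz}
[\Omega_r]_{\sigma+\delta}\lesssim L\,r^{-\delta/2}\,[\Omega_r]_\sigma.
\end{equation}
For a function with unrestricted frequencies the loss would be $r^{-\delta}$.

For $f\in\mathcal S$, fix $m>\gamma_f+1$ and define
\[
A_f(s)=\liminf_{r\to0}\frac{\log\,[\Omega_r]_{(1-s)/2}}{\log r},\qquad0\leq s\leq1.
\]

\begin{prop}\label{prop:A}
The function $A_f$ is nondecreasing and $\frac14$-Lipschitz, with $A_f(0)=\beta_f$ and $A_f(1)=\gamma_f$.
\end{prop}

\begin{proof}
Monotonicity is clear, and the Lipschitz bound is \eqref{eq:Lipschitz}. Lemma~\ref{lem:Osc}(c) gives $A_f(1)\geq\gamma_f$, and \eqref{eq:LP} gives the reverse inequality. By \eqref{eq:Pairing} for Dirac masses, $[\Omega_r]_{1/2}\leq\|\Omega_r\|_\infty\lesssim\sqrt L\,[\Omega_r]_{1/2}$. So $A_f(0)=\beta_f$ follows in the same way from Lemma~\ref{lem:Osc}(b) and \eqref{eq:LP}.
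\end{proof}

\section{Proof of Theorem~\ref{thm:UC}: Unique continuation from measurable sets}\label{sec:UC}

Fix $Z\subset\T$ with $|Z|>0$. Let $q$ be a product of distinct primes congruent to $1$ modulo $4$, so that $\Lambda$ reduces into $\Sigma_q$. For $t\in\T$ and $S\subset\Z/q\Z$, put
\[
Z_q(t)=\{a\in\Z/q\Z:t+a/q\in Z\},\qquad\rk_q(S,t)=\operatorname{rank}\big(e(as/q)\big)_{a\in Z_q(t),\,s\in S}.
\]

\begin{prop}\label{prop:Rank}
For every $\epsilon>0$ there is $q$ such that $\rk_q(\Sigma_q,t)=|\Sigma_q|$ for all $t$ outside a set of measure at most $\epsilon$.
\end{prop}

When the rank is $|\Sigma_q|$, the vector $(1,\dots,1)$ is a combination of the rows. Hence
\begin{equation}\label{eq:Determination}
f=\sum_{a\in Z_q(t)}\lambda_a\,f(\cdot+a/q),\qquad\sum_a|\lambda_a|\leq C_q,
\end{equation}
for all continuous $f$ with frequencies in $\Lambda$. The bound is uniform in $t$ because there are finitely many possible sets $Z_q(t)$. So Theorem~\ref{thm:UC} follows from the proposition.

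We will add one prime at a time, and show that each one nearly doubles
\[
\rho_q=\min_{\emptyset\neq S\subset\Sigma_q}\frac1{|S|}\int_\T\rk_q(S,t)\,dt.
\]
If $\ell\nmid q$, we identify $\Z/q\ell\Z$ with $\Z/q\Z\times\mathbb F_\ell$, and we write $S_s=\{u\in\mathbb F_\ell:(s,u)\in S\}$.

\begin{lem}\label{lem:Step}
Let $0<\rho<\rho_q$ and $\epsilon>0$. For every large enough $\ell$ there is $G\subset\T$ with $|G|\geq1-\epsilon$ and the following property. If $t\in G$, and $S\subset\Sigma_q\times\mathbb F_\ell$ satisfies $|S_s|\leq\rho\ell$ for all $s$, then $\rk_{q\ell}(S,t)=|S|$.
\end{lem}

\begin{proof}
\textbf{Step 1: Choice of $\ell$ and $G$.} For $B\subset\Z/q\Z$ let
\[
E_B=\{y\in\T:Z_q(y)=B\},\qquad E_B'=\bigcap_{0\leq j<q}(E_B-j/\ell).
\]
Translations are continuous in $L^1$, so $|E_B\setminus E_B'|\to0$ as $\ell\to\infty$. Also $M_\ell g\to\int g$ in $L^2$ for every $g\in L^2$. Hence $M_\ell\mathbf 1_{E_B'}\to|E_B|$ in $L^2$. With $\delta=2^{-q-1}(\rho_q-\rho)$, the set
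\[
G=\{t:M_\ell\mathbf 1_{E_B'}(t)\geq|E_B|-\delta\ \text{ for all }B\}
\]
therefore has measure at least $1-\epsilon$ for large $\ell$. We also take $\ell$ so large that it divides neither $q$ nor the norm of any nonzero minor of $(e(as/q))_{a,s}$.

Let $K=\mathbb Q(e(1/(q\ell)))$, let $\mathfrak p$ be a prime of $K$ above $\ell$, and let $\mathbb F$ be its residue field. A bar will denote reduction modulo $\mathfrak p$. Then $\overline{e(1/\ell)}=1$, the $q$ elements $\overline{e(s/q)}$ are distinct, and every submatrix of $(e(as/q))$ keeps its rank after reduction. For $y\in\T$ let
\[
V(y)=\Big\{\xi\in\mathbb F^{\Sigma_q}:\sum_s\overline{e(as/q)}\,\xi_s=0\ \text{ for all }a\in Z_q(y)\Big\}.
\]

\textbf{Step 2: A bound for all subspaces.} We claim that every subspace $W\subset\mathbb F^{\Sigma_q}$ satisfies
\begin{equation}\label{eq:Slope}
\int_\T\big(\dim W-\dim(W\cap V(y))\big)\,dy\geq\rho_q\dim W.
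\end{equation}
For the coordinate subspace indexed by $S'\subset\Sigma_q$, the integrand is $\rk_q(S',y)$, so \eqref{eq:Slope} holds by the definition of $\rho_q$. In general, we must show that
\[
\Delta(W)=\int_\T\dim(W\cap V(y))\,dy-(1-\rho_q)\dim W\leq0.
\]
Since $(W_1+W_2)\cap V$ contains $(W_1\cap V)+(W_2\cap V)$, we have
\[
\Delta(W_1+W_2)+\Delta(W_1\cap W_2)\geq\Delta(W_1)+\Delta(W_2).
\]
So the sum of two maximizers of $\Delta$ is a maximizer, and there is a maximizer $W_*$ that contains all the others. Let $D$ be the diagonal matrix with entries $\overline{e(s/q)}$. From $Z_q(y+1/q)=Z_q(y)-1$ we get $V(y+1/q)=DV(y)$. Thus $\Delta(DW)=\Delta(W)$, and $DW_*=W_*$. The eigenvalues of $D$ are distinct, so $W_*$ is a coordinate subspace, and $\Delta(W_*)\leq0$. This proves \eqref{eq:Slope}.

\textbf{Step 3: Reduction to polynomials.} Suppose that $t\in G$ and $\rk_{q\ell}(S,t)<|S|$. Write the points of $\frac1{q\ell}\Z/\Z$ as $a/q+b/\ell$. Then there are functions $F_s(b)=\sum_{u\in S_s}c_{s,u}\,e(ub/\ell)$ on $\mathbb F_\ell$, with $c_{s,u}\in K$ not all zero, such that
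\[
\sum_{s\in\Sigma_q}e(as/q)\,F_s(b)=0\qquad\text{whenever }a\in Z_q(t+b/\ell).
\]
After multiplying by a scalar, all the values $F_s(b)$ are $\mathfrak p$-integral and one of them is a unit. The vector $\Psi(b)=(\overline{F_s(b)})_s$ is then not identically zero, and
\begin{equation}\label{eq:Membership}
\Psi(b)\in V(t+b/\ell)\qquad\text{for all }b\in\mathbb F_\ell.
\end{equation}
Let $\tau$ be the shift $b\mapsto b+1$. The operator $\prod_{u\in S_s}(\tau-e(u/\ell))$ annihilates $F_s$, so $(\tau-1)^{|S_s|}$ annihilates $\overline{F_s}$. Every map $\mathbb F_\ell\to\mathbb F$ is a unique polynomial of degree less than $\ell$, and $\tau-1$ lowers a positive degree by exactly one. Hence $\Psi$ is a vector of polynomials of degree less than $\rho\ell$.

\textbf{Step 4: Counting the zeros of a determinant.} Let $W\subset\mathbb F^{\Sigma_q}$ be spanned by the coefficients of $\Psi$, and let $d=\dim W$, so that $1\leq d\leq q$. The coordinates of $\Psi$ in a basis of $W$ are linearly independent polynomials. We choose the basis so that they are monic, of degrees $n_1<\dots<n_d<\rho\ell$. Let
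\[
\mathcal W(X)=\det\big(\Psi(X),\Psi(X+1),\dots,\Psi(X+d-1)\big)=\det\big(\Psi,(\tau-1)\Psi,\dots,(\tau-1)^{d-1}\Psi\big).
\]
Its degree is at most $\sum_in_i-\binom d2$, and the coefficient of that degree is
\[
\det\big(n_i(n_i-1)\cdots(n_i-j+1)\big)_{1\leq i\leq d,\ 0\leq j<d}=\prod_{i<i'}(n_{i'}-n_i).
\]
This is nonzero in $\mathbb F$, since $n_d<\ell$. So $\mathcal W$ is a nonzero polynomial of degree at most $d\rho\ell$.

Let $\nu_B\in[0,d]$ be the value of $d-\dim(W\cap V(y))$ for $y\in E_B$. If $t+b/\ell\in E_B'$, then by \eqref{eq:Membership} the vectors $\Psi(b),\dots,\Psi(b+d-1)$ all lie in $W\cap V(t+b/\ell)$. The matrix that defines $\mathcal W$ then has rank at most $d-\nu_B$ at $X=b$, so $(X-b)^{\nu_B}$ divides $\mathcal W$. Adding these multiplicities, and using $t\in G$ and \eqref{eq:Slope}, we obtain
\[
d\rho\geq\sum_B\nu_B\,M_\ell\mathbf 1_{E_B'}(t)\geq\sum_B\nu_B|E_B|-2^q\delta d\geq d\rho_q-2^q\delta d>d\rho.
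\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Rank}]
We start from $\rho_1=|Z|>0$. Suppose that $0<\rho_q\leq1/2$, and apply Lemma~\ref{lem:Step} with $\rho=0.9\rho_q$ and $\epsilon=0.1$. The fibers of any $S\subset\Sigma_{q\ell}=\Sigma_q\times\Sigma_\ell$ have at most $(\ell+1)/2$ elements. Keeping $\min(|S_s|,\lfloor\rho\ell\rfloor)$ elements in each fiber, we get a subset with at least $2\lfloor\rho\ell\rfloor|S|/(\ell+1)$ elements, to which the lemma applies. For large $\ell$ this gives
\[
\rho_{q\ell}\geq0.9\,\frac{2\lfloor\rho\ell\rfloor}{\ell+1}\geq\frac32\,\rho_q.
\]
After finitely many steps we reach $\rho_q>1/2$. We then apply the lemma once more, with $1/2<\rho<\rho_q$, the given $\epsilon$, and $S=\Sigma_{q\ell}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Law}: The spectrum of singularities}\label{sec:Law}

\subsection{Propagation of smallness}
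We first show that a bound for $\Omega_r$ on the set where a Sobolev function is nonzero controls its capacitary norms on the whole circle.

\begin{prop}\label{prop:Remez}
Let $0\leq\sigma\leq1/2$ and $\sigma<\sigma_1<1$. Let $w\in H^{\sigma_1}$ be nonzero, and let $Z=\{w\neq0\}$. For every $\epsilon>0$ and all small enough $r$,
\[
[\Omega_r]_\sigma\leq r^{-\epsilon}\,\|\Omega_r\|_{L^\infty(Z)}.
\]
\end{prop}

\begin{proof}
Put $\lambda=\|\Omega_r\|_{L^\infty(Z)}$. We say that a function $u\geq0$ \emph{covers the level} $\lambda'$ if $u\geq1$ almost everywhere on $\{\Omega_r>\lambda'\}$.

\textbf{Step 1: From $Z$ to most of the circle.} Take $q$ from Proposition~\ref{prop:Rank} with exceptional measure $1/8$. Let $\mathcal B$ be the family of sets $B\subset\Z/q\Z$ for which $(e(as/q))_{a\in B,\,s\in\Sigma_q}$ has rank $|\Sigma_q|$. The function
\[
\widetilde w(t)=\max_{B\in\mathcal B}\ \min_{a\in B}|w(t+a/q)|
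\]
belongs to $H^{\sigma_1}$. It is positive exactly when $Z_q(t)\in\mathcal B$, hence on a set of measure at least $7/8$. Almost everywhere on this set, $\Omega_r\leq C_q\lambda$ by \eqref{eq:Determination} and \eqref{eq:Transfer}. So $u_0=\max(1-R\widetilde w,0)\in H^{\sigma_1}$ covers the level $C_q\lambda$ for any $R>0$. We fix $R$ so large that $\int u_0\leq1/4$. Note that $u_0$ does not depend on $r$.

\textbf{Step 2: Small primes.} Let $Q=L^{1/3}$ and $\Gamma=(2Q)^{4Q^2}$. Suppose that $u$ covers the level $\lambda'$ and $\int u\leq1/4$. Let $\Omega_r(t)>\Gamma\lambda'$ and $\ell\leq2Q$. By Lemma~\ref{lem:Relations}(b) and \eqref{eq:Transfer}, at most $(\ell-1)/2$ classes $b$ satisfy $\Omega_r(t+b/\ell)\leq\lambda'$. Thus $T_Qu(t)\geq1/2$ for almost every such $t$, and
\[
u'=4\,\Big|T_Qu-\int u\Big|
\]
covers the level $\Gamma\lambda'$.

Define $u_{j+1}=u_j'$ for $0\leq j\leq3$, and let $\delta=(\sigma_1-\sigma)/4$. By \eqref{eq:Multiplier} and $\log(2|k|)\lesssim|k|^\delta$, we have $\|u_j\|_{H^{\sigma_1-j\delta}}\lesssim Q^{-j}$. In particular $\int u_j\leq1/4$ when $r$ is small, so the iteration is legitimate. Hence $u_4$ covers the level $\Gamma^4C_q\lambda$, and $\|u_4\|_{H^\sigma}\lesssim L^{-4/3}$.

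\textbf{Step 3: Large primes.} Apply Lemma~\ref{lem:Split} with $\delta=0$ and with $L^{7/3}$ in place of $Q$. Using it on the set where $\Omega_r>\Gamma^4C_q\lambda$, we get
\[
\Omega_r\leq\Gamma^4C_q\lambda+CL^{7/6}\,[\Omega_r]_\sigma\,u_4+v\quad\text{a.e.},\qquad\|v\|_{H^\sigma}\lesssim L^{-1/6}\,[\Omega_r]_\sigma.
\]
Therefore $[\Omega_r]_\sigma\leq\Gamma^4C_q\lambda+C'L^{-1/6}[\Omega_r]_\sigma$. For small $r$ the last term can be absorbed. Since $\log\Gamma=O(L^{2/3}\log L)=o(L)$, the result follows.
\end{proof}

\subsection{A formula for the spectrum}

\begin{thm}\label{thm:Formula}
Let $f\in\mathcal S$ and $\beta_f\leq\alpha\leq\gamma_f$. For every open interval $J$,
\[
\dimH\{t\in J:\alpha_f(t)=\alpha\}=\dimH\{t:\alpha_f(t)\leq\alpha\}=\max\{s\in[0,1]:A_f(s)\leq\alpha\}.
\]
\end{thm}

\begin{proof}
Call the maximum $s_*$. By Proposition~\ref{prop:A}, $A_f(s_*)=\alpha$.

Let $\mu\in H^{-(1-s)/2}$ be a probability measure, and let $0<a<A_f(s)$. By \eqref{eq:Pairing}, $\int\sum_rr^{-a}\Omega_r\,d\mu<\infty$. Hence Lemma~\ref{lem:Osc}(a) shows that
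\begin{equation}\label{eq:Mu}
\alpha_f\geq A_f(s)\qquad\mu\text{-almost everywhere}.
\end{equation}
If $s_*<s<1$, then $A_f(s)>\alpha$, so $\{\alpha_f\leq\alpha\}$ carries no such measure. Its dimension is therefore at most $s_*$.

For the lower bound, let $\sigma=(1-s_*)/2$. Choose $\sigma_n\in(\sigma,1)$ decreasing to $\sigma$, and define the open sets
\[
U_n=\bigcup_{r\leq2^{-n}}\{t:\Omega_r(t)>r^{\alpha+1/n}\}.
\]
Suppose that a nonzero $w\in H^{\sigma_n}$ vanishes almost everywhere on $U_n$. Then $\Omega_r\leq r^{\alpha+1/n}$ almost everywhere on $\{w\neq0\}$ for all small $r$. Proposition~\ref{prop:Remez} gives $A_f(s_*)\geq\alpha+1/n$, which is false. So Lemma~\ref{lem:Baire} provides a probability measure $\mu$ on $J\cap\bigcap_nU_n$ that belongs to $H^{-(1-s)/2}$ for all $s<s_*$.

By Lemma~\ref{lem:Osc}(a), $\alpha_f\leq\alpha$ on $\bigcap_nU_n$. If $s_*=0$, then $\alpha=\beta_f$ and $\alpha_f\geq\alpha$ everywhere. If $s_*>0$, we let $s\uparrow s_*$ in \eqref{eq:Mu} and use the continuity of $A_f$. In both cases $\mu$ is carried by $\{t\in J:\alpha_f(t)=\alpha\}$. This set is thus nonempty, of dimension at least $s_*$.
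\end{proof}

The first half of Theorem~\ref{thm:Law} follows. Indeed, the formula shows that $d_f$ is nondecreasing and right-continuous on $[\beta_f,\gamma_f]$, with $d_f(\gamma_f)=1$. Moreover,
\[
\alpha'-\alpha=A_f(d_f(\alpha'))-A_f(d_f(\alpha))\leq\tfrac14\big(d_f(\alpha')-d_f(\alpha)\big).
\]

\subsection{Trajectories with a prescribed spectrum}
Let $d$ satisfy \eqref{eq:Admissible}, and put $A(s)=\min\{\alpha\in[\beta,\gamma]:d(\alpha)\geq s\}$. Then $A$ is nondecreasing and $\frac14$-Lipschitz, with $A(0)=\beta$, $A(1)=\gamma$ and $d(\alpha)=\max\{s:A(s)\leq\alpha\}$. By Proposition~\ref{prop:A} and Theorem~\ref{thm:Formula}, it suffices to find $f\in\mathcal S$ of the form \eqref{eq:f} with $A_f=A$.

Let $(s_j)_{j\geq1}$ be a dense sequence in $[0,1]$. Set $N_j=2^{10j}$, $q_j=\lfloor N_j^{s_j/2}\rfloor$, $K_j=\lfloor N_j^{(1-s_j)/2}\rfloor$, and
\[
f=\sum_{j\geq1}F_j,\qquad F_j(t)=\frac{N_j^{-A(s_j)}}{K_j}\sum_{K_j<n\leq2K_j}e(q_j^2n^2t).
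\]
The frequencies of $F_j$ lie in $[N_j/16,4N_j]$. Write $\widetilde A(s)=A(s)+(1-s)/4$, which is nonincreasing with $\widetilde A(1)=\gamma$. We have
\[
\|F_j\|_\infty=N_j^{-A(s_j)},\qquad\|F_j\|_2\simeq N_j^{-\widetilde A(s_j)}.
\]
Hence $\gamma_f=\gamma$ and $f\in\mathcal S$. Fix $s\in[0,1]$, and let $\sigma=(1-s)/2$.

To see that $A_f(s)\geq A(s)$, write $f=f_1+f_2$, where $f_1$ collects the blocks with $s_j\geq s$. For every small $\epsilon>0$, we have $f_1\in C^{A(s)-\epsilon}$ and $f_2\in H^{\widetilde A(s)-\epsilon}$. Lemma~\ref{lem:Osc} and \eqref{eq:Lipschitz} give
\[
[\Omega_rf]_\sigma\leq\|\Omega_rf_1\|_\infty+CLr^{-\sigma/2}\|\Omega_rf_2\|_2\lesssim r^{A(s)-3\epsilon}.
\]

For the reverse inequality, let $r=1/N_j$, and let $\mu_j$ be the uniform probability measure on $q_j^{-2}\Z/\Z$. On its support $F_j=r^{A(s_j)}$. Moreover, $F_j=f*\varphi_r$ if $\widehat\varphi$ equals $1$ on $[1/16,4]$ and is supported in $[1/32,8]$. By \eqref{eq:LP} and \eqref{eq:Pairing},
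\[
r^{A(s_j)}\lesssim[\Omega_r]_\sigma\Big(\sum_{q_j^2\mid k}\frac{(1+|k|)^{s-1}}{(1+r|k|)^4}\Big)^{1/2}\lesssim[\Omega_r]_\sigma\,\big(1+Lr^{s_j-s}\big)^{1/2}.
\]
Along a subsequence with $s_j\to s$, this gives $A_f(s)\leq A(s)$. The proof of Theorem~\ref{thm:Law} is complete. \qed

\section{Proof of Theorem~\ref{thm:Corner}: Filaments with a corner}\label{sec:Corner}

\subsection{The spectrum}
Since $\widehat\kappa$ is bounded, $\gamma_f\geq3/4$. Let $\widehat\varphi\geq0$ be smooth, nonzero and supported in $[2,4]$, and let $F_N=f*\varphi_{1/N}$. Then
\[
\sqrt N\,F_N(0)=\int_\T k_N(x_0-y)\,d\kappa(y),\qquad k_N(y)=\sqrt N\sum_{n\neq0}\widehat\varphi\Big(\frac{n^2}N\Big)\frac{e(ny)}{n^2}.
\]
The functions $k_N$ are uniformly bounded. They tend to a constant $c>0$ at $y=0$ and, by summation by parts, to $0$ elsewhere. Hence $\sqrt NF_N(0)\to c\,\kappa(\{x_0\})$, and for large $N$
\begin{equation}\label{eq:Peak}
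|F_N(0)|\gtrsim N^{-1/2}.
\end{equation}
So $\beta_f\leq1/2$. As $\beta_f\geq\gamma_f-1/4$, we must have $\beta_f=1/2$ and $\gamma_f=3/4$. Now \eqref{eq:Sandwich} gives the spectrum.

\subsection{The high-pass filters}
The upper bounds in \eqref{eq:Filters} hold for $R_x$, uniformly in $x\in\T$, by \cite[Remark 1.7(b) and Section 6]{BENV}. They pass to $f$ by \eqref{eq:Rkappa} and Minkowski's inequality.

Since $\|P_{\geq N}f\|_p\gtrsim\|F_N\|_p$, it suffices to prove the lower bounds for $F_N$.
\begin{itemize}
\item If $p>4$, use \eqref{eq:Peak} and Bernstein's inequality $\|F_N\|_\infty\lesssim N^{1/p}\|F_N\|_p$.

\item If $p<4$, note that $F_N$ has $O(\sqrt N)$ frequencies, so \eqref{eq:Peak} gives $\|F_N\|_2\gtrsim N^{-3/4}$. We also know that $\|F_N\|_3\lesssim N^{-3/4}$. By the Paley--Zygmund inequality, for some $c>0$ and all large $N$,
\begin{equation}\label{eq:PZ}
|\{t:|F_N(t)|\geq cN^{-3/4}\}|\geq c.
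\end{equation}

\item If $p=4$, we use Montgomery's lemma \cite{Mo}. It says that if the frequencies of $F$ omit $\omega(\varpi)$ classes modulo each prime $\varpi$ dividing a squarefree number $q$, then
\[
\sum_{(a,q)=1}|F(a/q)|^2\geq|F(0)|^2\prod_{\varpi\mid q}\frac{\omega(\varpi)}{\varpi-\omega(\varpi)}.
\]
Here $\omega(\varpi)=(\varpi-1)/2$ for odd $\varpi$. The large sieve inequality for $F_N^2$, followed by Cauchy--Schwarz in $a$, gives
\[
N\|F_N\|_4^4\gtrsim\sum_q\sum_{(a,q)=1}|F_N(a/q)|^4\geq|F_N(0)|^4\sum_q\frac1q\prod_{\varpi\mid q}\Big(\frac{\varpi-1}{\varpi+1}\Big)^2\gtrsim\frac{\log N}{N^2},
\]
where $q$ runs over the odd squarefree numbers up to $\sqrt N$.
\end{itemize}

Finally, by \eqref{eq:PZ}, the set of $t$ such that $|F_N(t)|\geq cN^{-3/4}$ for infinitely many dyadic $N$ has positive measure. On this set $\alpha_f\leq3/4$, by \eqref{eq:LP} and Lemma~\ref{lem:Osc}(a). By Remark~\ref{rem:ZeroOne}, $\alpha_f\leq3/4$ almost everywhere. The reverse inequality is \eqref{eq:Mu} for Lebesgue measure and $s=1$. \qed

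\section{Proof of Theorem~\ref{thm:Nonlinear}: The nonlinear flow}\label{sec:Nonlinear}

We use the following observation. Suppose that $z$ is bounded in $H^{s+1}_x$ and $z_t$ is bounded in $H^{s-1}_x$, locally in $(x,t)$. Interpolation gives, locally, $\|z(t)-z(t')\|_{H^{s+1-2\alpha}}\lesssim|t-t'|^\alpha$ for $0<\alpha<1$. If $\alpha<\theta$, then $s+1-2\alpha>1/2$. By the Sobolev embedding, $z$ is then locally $C^\alpha$ in $(x,t)$. Note that $\theta<1$.

Since $\psi$ is locally bounded in $H^s_x$, the equations \eqref{eq:Frame} show that the observation applies to $\boldsymbol N$. By Lemma~\ref{lem:Smoothing} below, it also applies to $z=e^{-i\mu t}u-e^{it\partial_x^2}u_0$, where $\mu=\sum_n|\widehat{u_0}(n)|^2$. Define
\[
\boldsymbol n(t)=e^{-i(kx_0+k^2t+\mu t)}\boldsymbol N(x_0+2kt,t),\qquad\zeta(t)=f\Big(\frac t{2\pi}\Big)+z(x_0,t).
\]
By \eqref{eq:Frame} and \eqref{eq:Galilean}, and since $\boldsymbol X_t\cdot\boldsymbol N=i\psi$,
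\[
\boldsymbol v=\operatorname{Im}(\bar\zeta\,\boldsymbol n),\qquad\zeta=-i\,\boldsymbol v\cdot\boldsymbol n.
\]
The functions $\boldsymbol n$ and $z(x_0,\cdot)$ are locally $C^\alpha$ for all $\alpha<\theta$. For such $\alpha$ we conclude that $\boldsymbol v\in\mathcal C^\alpha(2\pi t)$ if and only if $f\in\mathcal C^\alpha(t)$. This proves the first statement.

For the second, note that $\psi_x=\boldsymbol X_{xxx}\cdot\boldsymbol N$. So $u_0'$ has bounded variation and a jump at $x_0$. In other words, $\kappa=u_0''$ is a finite measure with an atom at $x_0$, and $\widehat{u_0}(n)=-\widehat\kappa(n)/n^2$ for $n\neq0$. Hence $u_0\in H^s$ for all $1<s<3/2$. After rescaling $x$, the function $f(-t)$ has the form \eqref{eq:Rkappa}, up to sign and an additive constant. Since $\theta>3/4$, the result follows from Theorem~\ref{thm:Corner} and from the statement on intervals in Theorem~\ref{thm:Law}. \qed

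\appendix

\section{A smoothing estimate for the cubic Schr\"odinger equation}\label{sec:Smoothing}

Estimates of the following type are well known. They were applied to the Talbot effect in \cite{ET} and to vortex filaments in \cite{CET}. At our regularity the proof is short, so we include it.

\begin{lem}\label{lem:Smoothing}
Let $s>1$, and let $u\in C(\R;H^s)$ be a $2\pi$-periodic solution of \eqref{eq:NLS} with datum $u_0$. Put $\mu=\sum_n|\widehat{u_0}(n)|^2$ and $z=e^{-i\mu t}u-e^{it\partial_x^2}u_0$. On bounded time intervals, $z$ is bounded in $H^{s+1}$ and $z_t$ is bounded in $H^{s-1}$.
\end{lem}

\begin{proof}
Write $u=e^{i\mu t}\sum_na_n(t)e^{inx-in^2t}$. Let $\langle n\rangle=1+|n|$, and let $h^s$ be the space of sequences with norm $\|\langle n\rangle^sa_n\|_{\ell^2}$. By conservation of mass,
\[
\dot a_n=-\frac i2|a_n|^2a_n+\frac i2\sum_{\substack{n_1-n_2+n_3=n\\n_1,n_3\neq n}}e^{it\omega}\,a_{n_1}\bar a_{n_2}a_{n_3},\qquad\omega=2(n-n_1)(n-n_3).
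\]
Since $H^s$ is an algebra, $\dot a$ is locally bounded in $h^s$. The first term on the right is locally bounded in $h^{s+1}$.

In the sum, each $n_j$ is within $|\omega|$ of $n$. Hence $\langle n\rangle\leq2|\omega|\min_j\langle n_j\rangle$, and
\[
\frac{\langle n\rangle^{s+1}}{|\omega|}\lesssim\max_j\langle n_j\rangle^s\,\min_j\langle n_j\rangle.
\]
As $s>1$, we have $\sum_n\langle n\rangle^{1/2}|a_n|\lesssim\|a\|_{h^s}$. By Young's inequality, the trilinear sum with weight $1/|\omega|$ therefore maps $h^s\times h^s\times h^s$ to $h^{s+1}$. Integrating $e^{it\omega}$ by parts in time, we find that $a(t)-a(0)$ is locally bounded in $h^{s+1}$. This is the bound for $z$. The bound for $z_t$ follows from $z_t=iz_{xx}+\sum_n\dot a_ne^{inx-in^2t}$.
\end{proof}

\end{document}
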